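\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Relaxation of the asymmetric exclusion process]{The Rate of Relaxation to Equilibrium in the Asymmetric Simple Exclusion Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

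\begin{abstract}
Symmetric conservative particle systems on $\Z$ relax to equilibrium at the diffusive rate $t^{-1/2}$. For asymmetric systems, KPZ scaling predicts the rate $t^{-2/3}$. We prove this for the asymmetric simple exclusion process, at every density and every nonzero asymmetry. In equilibrium, the mutual information between the whole initial configuration and any $\ell$ consecutive sites at time $t$ is of order $\ell t^{-2/3}$, uniformly in $\ell$. For a local function $f$, the variance of $P_tf$ is of order $t^{-2/3}$ if the equilibrium mean of $f$ has nonzero derivative in the density, and is polynomially smaller otherwise. The proof shows that the future and the past each depend on the present only through its height function on a random set, and that these two sets rarely come close.
\end{abstract}
\maketitle

\section{Introduction}

Fix $q\in[0,1)$ and $\rho\in(0,1)$. In the asymmetric simple exclusion process (ASEP), each site of $\Z$ holds at most one particle. Particles jump one step to the right at rate $1$ and one step to the left at rate $q$, and jumps onto occupied sites are suppressed. The case $q=0$ is the totally asymmetric process (TASEP). The Bernoulli product measure $\nu_\rho$ of density $\rho$ is invariant. We write $(\eta_t)_{t\in\mathbb R}$ for the stationary process and $P_t$ for its semigroup.

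We ask how fast the process forgets its initial state. For $\ell\ge1$ let
$$\cI(t,\ell):=I\big(\eta_0\,;\,(\eta_t(1),\dots,\eta_t(\ell))\big),$$
where $I$ denotes mutual information. Equivalently, take the law of $\ell$ consecutive sites at time $t$ given the entire configuration $\eta_0$, compute its relative entropy with respect to $\nu_\rho$, and average over $\eta_0$. We determine the order of this quantity.

\begin{maintheorem}\label{t:info}
There are constants $c,C\in(0,\infty)$, depending only on $q$ and $\rho$, such that for all $t\ge1$ and $\ell\ge1$,
$$c\,\ell\,t^{-2/3}\le \cI(t,\ell)\le C\,\ell\,t^{-2/3}.$$
\end{maintheorem}

By Pinsker's inequality, ASEP started from a typical fixed configuration is therefore close to $\nu_\rho$ in total variation on any given window of length $o(t^{2/3})$.

\subsection{Background}
Because the number of particles is conserved, exclusion processes on $\Z$ have no spectral gap, and one expects algebraic relaxation. For reversible dynamics this is well understood. Bertini and Zegarli\'nski \cite{BZ99} obtained algebraic decay for symmetric exclusion from Nash inequalities. Janvresse, Landim, Quastel and Yau \cite{JLQY99} showed for symmetric zero-range processes on $\Z^d$ that $\Var(P_tf)=C\tilde f'(\rho)^2t^{-d/2}+o(t^{-d/2})$, where $\tilde f(\rho)$ is the equilibrium mean of the local function $f$.

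For driven systems in one dimension, van Beijeren, Kutner and Spohn \cite{BKS85} predicted that density fluctuations spread over a distance $t^{2/3}$. This was confirmed for TASEP by Ferrari and Spohn \cite{FS06} and for ASEP by Bal\'azs and Sepp\"al\"ainen \cite{BS10}; see also \cite{QV07,Agg18,LS23}. These results concern the current and the two-point function. The two-point function describes the part of $\E[\eta_t(0)\mid\eta_0]$ that is linear in $\eta_0$, and the lower bound in Theorem \ref{t:info} follows quickly from \cite{BS10}. An upper bound has to control all the nonlinear dependence as well, down to the scale of single sites.

Convergence to local equilibrium, without a rate, was proved by Bahadoran and Mountford \cite{BM06}. In the totally asymmetric setting, last passage percolation gives quantitative results in total variation. These include local stationarity on windows of length $o(t^{2/3})$ \cite{BBS21} and the mixing time on a ring \cite{SS22}. Such estimates do not give the order of the entropy per site, which involves windows much longer than $t^{2/3}$. To our knowledge, the upper bound in Theorem \ref{t:info} is new even for $q=0$.

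\subsection{An outline of the proof}
We look at the process from time $0$ and compare the times $-t$ and $t$. Given $\eta_0$, the past and the future are independent. In reversed time the holes perform an ASEP with the original rates.

Most of the work takes place on a finite segment. For large $t$, let $s$ be the largest power of $4$ not exceeding $t^{2/3}$, and put $N:=s^3$. The \emph{closed} ASEP on $\{1,\dots,N\}$ is the one in which no particle enters or leaves. Let $\eta\in\{0,1\}^N$ have law $\nu_\rho$. Given $\eta$, let $Y$ and $X$ be the states at time $t$ of two independent closed ASEPs, started from $\eta$ and from $1-\eta$ respectively. The upper bound in Theorem \ref{t:info} reduces to the following estimate.

\begin{proposition}\label{p:segment}
For all large $t$ we have $I(X;Y)\le CN/s$.
\end{proposition}

The closed ASEP can be run by first sampling a random permutation and then passing the initial configuration through a queue. In this description, $Y$ depends on the height function of $\eta$ only at the near-minimizers of a family of variational problems. We call these points \emph{forward roots}. Similarly, $X$ depends only on the heights at the \emph{backward roots}.

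It is not enough to show that roots are sparse, since a single height already carries entropy of order $\log t$. We use instead that forward roots lie near peaks of the height function and backward roots lie near valleys. If roots of both kinds fall in an interval of length $g$, then three independent random walks must stay ordered from scale $g$ almost up to scale $s$. This has probability much smaller than $g/s$ (Proposition \ref{p:apart}).

Hence the two kinds of roots can be separated by gaps whose description costs $O(1)$ entropy per length $s$. The random increment across a gap hides the exact heights on one side from the other side. Once the gaps and the rounded heights are known, the joint law of $X$ and $Y$ is dominated by a product measure, up to a constant factor per gap. Proposition \ref{p:segment} follows.

\subsection*{Local functions}
Our second result is an asymmetric counterpart of the theorem of \cite{JLQY99}. For a function $f$ of finitely many sites, put $\tilde f(p):=\int f\,d\nu_p$. Let $\cV(t):=\Var(\E[\eta_t(0)\mid\eta_0])$.

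\begin{maintheorem}\label{t:var}
For $t\ge1$ we have $ct^{-2/3}\le\cV(t)\le Ct^{-2/3}$. Moreover, for every local function $f$,
$$\Var_{\nu_\rho}(P_tf)=\tilde f'(\rho)^2\,\cV(t)+O\big(t^{-2/3-1/20}\big),$$
where the implied constant depends on $f$, $q$ and $\rho$.
\end{maintheorem}

Both theorems average over an initial configuration drawn from $\nu_\rho$. We do not treat specific initial data such as the alternating configuration, and we do not prove that $t^{2/3}\cV(t)$ converges.

\subsection*{Organization of the paper}
Section \ref{s:inputs} sets up the queueing description and an exponential identity for the current. Section \ref{s:roots} shows that the two kinds of roots stay apart. Proposition \ref{p:segment} and Theorem \ref{t:info} are proved in Section \ref{s:info}, and Theorem \ref{t:var} in Section \ref{s:var}. Constants $c,C$ depend only on $q$ and $\rho$, except in Section \ref{s:var}, where they may also depend on $f$. Unless stated otherwise, $t$ is large.

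\section{Algebraic inputs and their consequences}\label{s:inputs}

Put $v(p):=(1-q)(1-2p)$, the characteristic speed at density $p$. Throughout,
$$K:=\lceil(\log t)^2\rceil,\qquad D:=K^2+K.$$
The \emph{counting function} of $\eta\in\{0,1\}^N$ is $S(z):=\eta(1)+\dots+\eta(z)$, for $0\le z\le N$. It serves as our height function.

\subsection{Standard estimates}
Let $Z_t$ be the position of a second class particle started at the origin, with the other sites distributed according to $\nu_\rho$. Recall that $\Cov(\eta_0(0),\eta_t(x))=\rho(1-\rho)\P(Z_t=x)$. The next theorem is needed only for the lower bounds.

\begin{theorem}[\cite{BS10}]\label{t:second}
For all large $t$ we have $\E|Z_t-v(\rho)t|\le Ct^{2/3}$.
\end{theorem}

We write $H$ for Shannon entropy and use three standard inequalities:
\begin{align}
I(X;Y)&\le I(X';Y')+H(X\mid X')+H(Y\mid Y'),\label{e:perturb}\\
H(X\mid X')&\le\big(1+N\,\P(X\ne X')\big)\log2\quad\text{if }X\text{ takes at most }2^N\text{ values},\label{e:fano}\\
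I(X;(Y_1,\dots,Y_k))&\ge\textstyle\sum_j I(X;Y_j)\quad\text{if }Y_1,\dots,Y_k\text{ are independent}.\label{e:super}
\end{align}

Let $T_i$ be the Markov kernel that acts on the sites $(i,i+1)$ as follows. It replaces $10$ by $01$, it replaces $01$ by $10$ with probability $q$, and otherwise it does nothing. ASEP is obtained by applying each $T_i$ at the rings of an independent Poisson clock of rate one.

Consider two systems that agree initially on $\{1,\dots,N\}$ and use the same clocks and coins on the bonds of this segment, but may behave differently at its ends. A disagreement advances into the segment only when the bond in front of it rings. A Poisson tail bound therefore gives
\begin{equation}\label{e:speed}
\P\big(\text{the systems differ at some site of }[5t,N-5t]\text{ by time }t\big)\le Ce^{-t}.
\end{equation}
If $N\le t^2$, then \eqref{e:fano} shows that at any time $u\le t$, the conditional entropy of either configuration on $\{1,\dots,N\}$ given the other is at most $Ct$.

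\subsection{Random permutations and queues}
Given a word $(i_1,\dots,i_k)$, place $N$ strands at the positions $1,\dots,N$ and successively exchange the strands at positions $i_j$ and $i_j+1$. Let $w(x)$ be the final position of the strand that starts at $x$. The word is \emph{reduced} if no two strands are exchanged twice.

The kernels $T_i$ satisfy the relations of the Hecke algebra:
$$T_i^2=q+(1-q)T_i,\qquad T_iT_{i+1}T_i=T_{i+1}T_iT_{i+1},\qquad T_iT_j=T_jT_i\quad(|i-j|\ge2).$$
Hence, for a reduced word, the kernel $T_w:=T_{i_1}\cdots T_{i_k}$ depends only on $w$. The following is the Hecke algebra form of the colour-position symmetry; see \cite{AAV11,BB21,Buf20}.

\begin{lemma}\label{l:hecke}
There is a random permutation $W$ of $\{1,\dots,N\}$ such that the time $t$ transition kernel of the closed ASEP equals $\E T_W$, and $W^{-1}$ has the same law as $W$.
\end{lemma}

\begin{proof}
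The abstract algebra with these relations has basis $(T_w)$ \cite[Chapter 7]{Hum90}. By the quadratic relation, each $T_wT_i$ is a convex combination of basis elements. Hence so is $\exp(t\sum_i(T_i-1))$, and we take its coefficients as the law of $W$. Reversing words defines an anti-automorphism that fixes this element and sends $T_w$ to $T_{w^{-1}}$.
\end{proof}

We sample from $T_w$ using a priority queue with rejections, of the kind used by Martin \cite{Mar20} to construct multi-type stationary measures. Let $G=(G_1,\dots,G_N)$ be positive integers. Start with $\cH=\emptyset$, and for $x=1,\dots,N$ do the following.
\begin{itemize}
\item If $\eta(x)=0$, add $w(x)$ to $\cH$.
\item If $\eta(x)=1$ and at least $G_x$ elements of $\cH$ exceed $w(x)$, replace the $G_x$-th largest element of $\cH$ by $w(x)$.
\item Otherwise leave $\cH$ unchanged.
\end{itemize}
Let $\Psi(w,G,\eta)$ be the configuration whose set of holes is the final $\cH$.

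\begin{lemma}\label{l:queue}
If the $G_x$ are independent and $\P(G_x>k)=q^k$ for all $k\ge1$, then $\Psi(w,G,\eta)$ has law $T_w(\eta,\cdot)$.
\end{lemma}

\begin{proof}
Use the reduced word given by insertion sort. Before stage $x$, the strands $1,\dots,x-1$ occupy the first $x-1$ positions in increasing order of $w$. During stage $x$, strand $x$ moves left past those with a larger value of $w$.

Regard the particles as sitting on the strands. At an exchange, both strands keep their contents, with one exception. If the moving strand is occupied and the other one is vacant, the particle changes strands with probability $1-q$. So a particle on strand $x$ is left on the $G_x$-th vacant strand that it passes, if there is one. Thus $\cH$ records the values of $w$ on the vacant strands.
\end{proof}

From now on we replace each $G_x$ by $\min(G_x,K)$. This changes $G$ with probability at most $Nq^K\le t^{-100}$.

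For $0\le y,z\le N$, define
$$R_y(z):=\#\{x\le z:w(x)>y\},\qquad A_y(z):=R_y(z)-S(z).$$
We will often use the following monotonicity:
\begin{equation}\label{e:monge}
\text{if }y\le y',\text{ then }R_y-R_{y'}\text{ is nondecreasing.}
\end{equation}
Let $Q_y(z)$ be the number of elements of $\cH$ larger than $y$ after step $z$, and put $U_y:=Q_y-A_y$. Checking the four cases given by the value of $\eta(z)$ and by whether $w(z)>y$, we find that $U_y(0)=0$ and
\begin{equation}\label{e:rec}
U_y(z)=U_y(z-1)+\mathbf 1\big\{A_y(z)=A_y(z-1)-1,\ \ A_y(z-1)+U_y(z-1)<G_z\big\}.
\end{equation}
We always have $Q_y\ge0$, and just after an increase of $U_y$ we have $Q_y\le K-1$. Therefore
\begin{equation}\label{e:var}
0\le U_y(z)+\min_{z'\le z}A_y(z')\le K-1.
\end{equation}
Finally, $A_y(N)=N-y-S(N)$, and $\Psi$ conserves the number of particles. It follows that
\begin{equation}\label{e:output}
y\mapsto U_y(N)\text{ is the counting function of }\Psi(w,G,\eta).
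\end{equation}
For $q=0$ this is the usual variational formula for TASEP. An approximate last passage formula for $q>0$, obtained from line ensembles, plays a central role in \cite{ACH24}.

\subsection{Roots determine the output}
Formula \eqref{e:var} gives the output only up to an error $K$, which is too crude for entropy estimates. We now show that the near-minimizers determine it exactly, with high probability. Call $z$ a \emph{root for $y$} if
$$A_y(z)\le\min A_y+D.$$
Let $\cR(w,\eta)\subset\{0,\dots,N\}$ be the set of points that are roots for some $y$. This set does not depend on $G$.

\begin{lemma}\label{l:stable}
Fix $w$, $\eta$ and $\hat\eta$. Suppose that the counting function of $\hat\eta$ is at most $S$ everywhere and equals $S$ on $\cR(w,\eta)$. Then
$$\P\big(\Psi(w,G,\eta)\ne\Psi(w,G,\hat\eta)\big)\le t^{-100}.$$
\end{lemma}

\begin{proof}
Fix $y$, drop it from the notation, and use hats for the quantities built from $\hat\eta$. Let $m:=\min A$. We have $\hat A\ge A$, with equality wherever $A\le m+D$. So $A$ and $\hat A$ have the same minimum, and they first take a value at most $m+K^2$ at the same point $\sigma$. If $\sigma=0$, then $U(\sigma)=\hat U(\sigma)=0$. If $\sigma>0$, then \eqref{e:var} gives
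\begin{equation}\label{e:start}
-m-K^2\le U(\sigma),\,\hat U(\sigma)\le-m-K^2+K-1.
\end{equation}

In both cases $U$ and $\hat U$ are at least $-m-K^2$ from $\sigma$ onwards. For such a value, the event in \eqref{e:rec}, whether written with $A$ or with $\hat A$, forces $A\le m+D$ at both $z-1$ and $z$. There $A$ and $\hat A$ agree. Thus after $\sigma$, the processes $U$ and $\hat U$ obey the same recursion. Whenever the larger one increases, so does the smaller, and hence $|U-\hat U|$ is nonincreasing. This settles the case $\sigma=0$.

Let $\sigma>0$. By \eqref{e:var} and \eqref{e:start}, the smaller process increases at least $K^2-K$ times after $\sigma$. It increases at a down step $z$ of $A$ exactly when $G_z>k$, where $k$ is its current value plus $A(z-1)$. Given the past and this event, $G_z=k+1$ with probability at least $1-q$. In that case $|U-\hat U|$ drops by one, unless it is already zero. The initial difference is less than $K$, so
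$$\P\big(U(N)\ne\hat U(N)\big)\le\P\big(\mathrm{Bin}(K^2-K,1-q)<K\big)\le e^{-cK^2}.$$
Now sum over $y$ and use \eqref{e:output}.
\end{proof}

\subsection{An exponential identity}
The last input is a version of an identity of Rains \cite{Rai00}. Its use in coupling arguments is due to Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS23}, and Landon and Sosoe \cite{LS23} extended it to the six-vertex model and ASEP. We include a short proof of the form we need.

Fix integers $y,z_0\in[6t,N-6t]$. Start the closed ASEP from the product measure $\mu$ with density $\alpha$ on the sites $x\le z_0$ and density $\beta$ on the sites $x>z_0$. Define the flux
$$J:=\#\{\text{particles in }[1,z_0]\text{ at time }0\}-\#\{\text{particles in }[1,y]\text{ at time }t\}.$$
Put $\lambda(p):=\log\frac p{1-p}$ and $j(p):=(1-q)tp(1-p)-(y-z_0)p$.

\begin{lemma}\label{l:rains}
Let $\theta:=\lambda(\beta)-\lambda(\alpha)$. The law of $J$ is within $Ce^{-t}$ in total variation of the law of a random variable $J_*$ satisfying
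$$\log\E e^{\theta J_*}=\int_\alpha^\beta j(p)\,d\lambda(p).$$
\end{lemma}

\begin{proof}
Attach reservoirs to the segment. At site $1$, particles enter at rate $\alpha$ and leave at rate $q(1-\alpha)$. At site $N$, they enter at rate $q\beta$ and leave at rate $1-\beta$. Let $J_0$ be the net current of this system across the bond $(z_0,z_0+1)$ up to time $t$. Let $S_t$ be its counting function at time $t$, and put $J_*:=J_0+S_t(z_0)-S_t(y)$. By \eqref{e:speed}, $J_*=J$ outside an event of probability $Ce^{-t}$.

Let $\mathcal L$ be the generator matrix, with the off-diagonal entries for right and left jumps across $(z_0,z_0+1)$ multiplied by $e^\theta$ and $e^{-\theta}$ respectively. We compute $(\mu\mathcal L)(\eta)/\mu(\eta)$. Each bond $(x,x+1)$ contributes $(1-q)(\eta(x+1)-\eta(x))$; for $x=z_0$ this holds by the choice of $\theta$. The reservoirs contribute $(1-q)(\eta(1)-\alpha)$ and $(1-q)(\beta-\eta(N))$. The sum telescopes, and so $\mu\mathcal L=(1-q)(\beta-\alpha)\mu$.

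It follows that the law at time $t$, weighted by $e^{\theta J_0}$, equals $e^{(1-q)(\beta-\alpha)t}\mu$. Integrating $e^{\theta(S_t(z_0)-S_t(y))}$ against this measure gives, for either sign of $y-z_0$,
$$\E e^{\theta J_*}=e^{(1-q)(\beta-\alpha)t}\Big(\frac{1-\beta}{1-\alpha}\Big)^{y-z_0}.$$
This is the claimed formula, because $d\lambda(p)=dp/(p(1-p))$.
\end{proof}

\section{Forward and backward roots rarely come close}\label{s:roots}

Let $\eta$ have law $\nu_\rho$. Let $W,\widetilde W$ be permutations as in Lemma \ref{l:hecke}, and let $G,\widetilde G$ be truncated geometric sequences as above. We take all five to be independent. The sets of forward and backward roots are
$$\cF:=\cR(W,\eta),\qquad \cB:=\cR(\widetilde W,1-\eta).$$
This section proves the following estimate. What matters is that the exponent is larger than one.

\begin{proposition}\label{p:apart}
Let $t^{1/10}/4\le g\le s$, and let $[a,b]\subset[20t,N-20t]$ be an interval with integer endpoints and length $3g$. Then
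$$\P\big([a,b]\text{ meets both }\cF\text{ and }\cB\big)\le C(g/s)^{4/3}.$$
\end{proposition}

We need two lemmas. The first bounds how far a root can lie to the right of the characteristic line. Put $\rho_*:=\frac12\min(\rho,1-\rho)$.

\begin{lemma}\label{l:local}
Let $p\in[\rho_*,1-\rho_*]$, let $1\le r\le t^{1/100}$, and let $y\in[10t,N-10t]$ be an integer. Define roots using $W$ and an independent configuration of law $\nu_p$. With probability at least $1-Ce^{-cr^3}-Ct^{-100}$, every root $z$ for $y$ satisfies $z<y-v(p)t+rs$.
\end{lemma}

\begin{lemma}\label{l:three}
Let $u,n\ge1$ be integers. Three independent walks with Bernoulli$(\rho)$ steps, started from $u$, $0$ and $-u$, remain strictly ordered for $n$ steps with probability at most $Cu^3n^{-3/2}$.
\end{lemma}

We first deduce the proposition from these lemmas. The proof bounds the increments of $R_y$ by those of a stationary system with a slightly different density. In last passage percolation this comparison is due to Cator and Pimentel \cite{CP15}, and it was combined with random walk persistence estimates in \cite{BBS20}.

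\begin{proof}[Proof of Proposition \ref{p:apart}]
Put $\delta:=g/s$, which we may assume to be small. Set
$$r:=\delta^{-1/100},\qquad n:=\lfloor s/r^2\rfloor,\qquad \varepsilon:=\frac{2rs}{(1-q)t},\qquad y_0:=\lfloor a+v(\rho)t-rs\rfloor.$$
Note that $\varepsilon\le Crs^{-1/2}$. We may discard events of probability at most $Ce^{-cr^2}+Ct^{-100}$, since this is at most $C\delta^2$.

\emph{Step 1: a root constrains $S$ to its right.}
By Lemma \ref{l:local}, we may assume that all roots for $y_0$ are smaller than $a$. Let $z_*<a$ minimize $A_{y_0}$. For $y\le y_0$ and $z\ge a$, \eqref{e:monge} gives
$$A_y(z)-A_y(z_*)\ge A_{y_0}(z)-A_{y_0}(z_*)>D.$$
So a point $z\in[a,b]\cap\cF$ must be a root for some $y>y_0$. Using \eqref{e:monge} again, we get for all $z'\ge z$ that
\begin{equation}\label{e:step1}
S(z')-S(z)\le R_y(z')-R_y(z)+D\le R_{y_0}(z')-R_{y_0}(z)+D.
\end{equation}

\emph{Step 2: comparison with a random walk.}
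Take a configuration $\xi$ of law $\nu_{1-\rho-\varepsilon}$ and a copy $G'$ of $G$, independent of each other and of everything else. Let $h(y)$ be the number of holes of $\xi$ in $[1,y]$. Let $V^+(z)$ be the number of holes of $\Psi(W^{-1},G',\xi)$ in $[1,z]$. Then $V^+$ is independent of $\eta$. By Lemmas \ref{l:hecke} and \ref{l:queue}, by \eqref{e:speed} and by stationarity, the steps of $V^+$ on $[a,b+n]$ are within $Ct^{-100}$ in total variation of independent Bernoulli$(\rho+\varepsilon)$ variables.

We have $\#\{x\le y:W^{-1}(x)>z\}=R_y(z)+y-z$. So for the pair $(W^{-1},\xi)$, the analogue of the function $A$ at the output point $z$ is $y\mapsto R_y(z)+h(y)-z$. By \eqref{e:var} and \eqref{e:output},
$$M(z)-K\le V^+(z)\le M(z),\qquad\text{where }M(z):=\min_y\big(R_y(z)+h(y)\big).$$
Apply Lemma \ref{l:local} to $(W^{-1},\xi)$ at the output point $b+n$. Since $-v(1-\rho-\varepsilon)t=v(\rho)t-4rs$, we may assume that the minimum defining $M(b+n)$ is attained at some
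$$y<b+n+v(\rho)t-3rs\le a+v(\rho)t-rs.$$
In particular $y\le y_0$. By \eqref{e:monge}, for each $z'\le b+n$ the minimum defining $M(z')$ is also attained at some $y'\le y_0$. For $z\le z'$ we then have
$$M(z')-M(z)\ge R_{y'}(z')-R_{y'}(z)\ge R_{y_0}(z')-R_{y_0}(z).$$
Together with \eqref{e:step1}, this shows that if $z\in[a,b]\cap\cF$, then
\begin{equation}\label{e:step2}
(V^+-S)(z')\ge(V^+-S)(z)-D-K\qquad\text{for }z\le z'\le b+n.
\end{equation}

The drift of $V^+-S$ over $[a,b]$ is $3g\varepsilon\le C\sqrt g$. By Hoeffding's maximal inequality, we may assume that $V^+-S$ oscillates by at most $r\sqrt g$ on $[a,b]$. Also $D+K\le\sqrt g$. Put $u:=\lceil3r\sqrt g\rceil$. If $[a,b]$ meets $\cF$, then \eqref{e:step2} gives
\begin{equation}\label{e:above}
u+V^+(b+k)-V^+(b)>S(b+k)-S(b)\qquad\text{for }0\le k\le n.
\end{equation}

\emph{Step 3: three ordered walks.}
Repeat Steps 1 and 2 for $\widetilde W$ and $1-\eta$, with $1-\rho$ in place of $\rho$ and with new auxiliary variables. Let $\widetilde V$ be the resulting walk, and put $V^-(z):=z-\widetilde V(z)$. Up to the same error, $V^-$ has independent Bernoulli$(\rho-\varepsilon)$ steps on $[a,b+n]$. If $[a,b]$ meets $\cB$, then outside the discarded events,
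\begin{equation}\label{e:below}
S(b+k)-S(b)>-u+V^-(b+k)-V^-(b)\qquad\text{for }0\le k\le n.
\end{equation}

The walks $V^+$, $S$ and $V^-$ are independent. If all three had Bernoulli$(\rho)$ steps, Lemma \ref{l:three} would bound the probability that \eqref{e:above} and \eqref{e:below} both hold by $Cr^6\delta^{3/2}$. Since $n\varepsilon^2\le C$, the likelihood ratio that changes the parameters of the outer walks to $\rho\pm\varepsilon$ has bounded $100$th moment. H\"older's inequality now gives the bound $C(r^6\delta^{3/2})^{99/100}\le C\delta^{4/3}$.
\end{proof}

\subsection{Proofs of the two lemmas}
The first proof follows the exit point argument of \cite{EJS23}.

\begin{proof}[Proof of Lemma \ref{l:local}]
Let $z_0:=\lceil y-v(p)t+rs\rceil$ and $\theta:=rs/(2t)$. Define $p_1<p_2$ by $\lambda(p_i)=\lambda(p)+i\theta$. Let $\eta^0$ be the given configuration of law $\nu_p$. Obtain $\eta^1$ from $\eta^0$ by independently adding particles to the right of $z_0$, so that the density there becomes $p_1$. Obtain $\eta^2$ from $\eta^1$ by resampling the sites $x\le z_0$ with density $p_2$. With $S^i$ the counting function of $\eta^i$, put
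$$B^i(z):=R_y(z)-S^i(z)+S^i(z_0).$$
On $[0,z_0]$ we have $B^1=B^0$, and on $[z_0,N]$ we have $B^2=B^1\le B^0$.

Suppose that some $z\ge z_0$ is a root for $y$. Then $\min_{[z_0,N]}B^0\le\min_{[0,z_0]}B^0+D$. The same inequality then holds for $B^1$, and so
$$\min B^2\le\min_{[z_0,N]}B^1\le\min B^1+D.$$
Let $J^i$ be the flux computed from the initial state $\eta^i$ and the final state $\Psi(W,G,\eta^i)$. By \eqref{e:var} and \eqref{e:output}, $\min B^i-K\le J^i\le\min B^i$. Hence $J^2\le J^1+D+K$.

By Lemmas \ref{l:hecke}, \ref{l:queue} and \ref{l:rains}, we may replace $J^i$ by the corresponding $J^i_*$ outside an event of probability $Ct^{-100}$. By the Markov and Cauchy--Schwarz inequalities,
\begin{align*}
\P(J^2_*\le J^1_*+D+K)&\le e^{\theta(D+K)/2}\big(\E e^{\theta J^1_*}\,\E e^{-\theta J^2_*}\big)^{1/2}\\
&\le C\exp\Big(\frac12\int_p^{p_1}j\,d\lambda-\frac12\int_{p_1}^{p_2}j\,d\lambda\Big).
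\end{align*}
Since $\lambda'\ge4$, we have $p_2-p\le rs/(4t)$. So for $p'\in[p,p_2]$,
$$j'(p')=v(p')t-(y-z_0)\ge rs-2t(p'-p)\ge rs/2.$$
Thus, as a function of $\lambda$, $j$ has derivative at least $crs$ on the range of integration. The two integrals are over adjacent $\lambda$-intervals of length $\theta$. The exponent is therefore at most $-crs\theta^2\le-cr^3$.
\end{proof}

The second proof uses the Vandermonde martingale for non-colliding walks; see \cite{KOR02}.

\begin{proof}[Proof of Lemma \ref{l:three}]
Let $\Delta(x):=(x_1-x_2)(x_1-x_3)(x_2-x_3)$. The expectation of $\Delta$ after one step from $x$ is an antisymmetric polynomial in $x$ of degree three with leading part $\Delta$, and so it equals $\Delta(x)$. Hence the value $\Delta_n$ along the walks is a martingale. Each gap changes by at most one per step, so $\Delta$ vanishes at the first time $\tau$ at which the strict order fails. Therefore $\E[\Delta_n;\tau>n]=2u^3$.

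If $\tau>n$ and $\Delta_n\le\kappa^3n^{3/2}$, then some gap at time $n$ is an integer in $[1,\kappa\sqrt n]$. Given the walks up to time $\lfloor n/2\rfloor$, this has probability at most $C\kappa$. Fix $\kappa$ with $C\kappa\le1/8$. Markov's inequality gives
$$\P(\tau>n)\le Cu^3n^{-3/2}+\tfrac18\P(\tau>\lfloor n/2\rfloor).$$
For $n\ge2$ we have $(n/\lfloor n/2\rfloor)^{3/2}\le3^{3/2}<8$, and the lemma follows by induction on $n$.
\end{proof}

\section{The past and the future share little information}\label{s:info}

We now prove Proposition \ref{p:segment} and Theorem \ref{t:info}. We begin by partitioning $[0,N]$ so as to separate $\cF$ from $\cB$.

Let $s_0$ be the largest power of $4$ not exceeding $t^{1/10}$. A \emph{cell} is an interval $\Lambda=[mg,(m+1)g]\subset[0,N]$, where $m$ is an integer and $g\in\{s_0,4s_0,16s_0,\dots,s\}$. We write $|\Lambda|=g$ for its length and $z_\Lambda$ for its right endpoint. If $g<s$, the \emph{parent} of $\Lambda$ is the cell of length $4g$ that contains it.

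Call $\Lambda$ \emph{crowded} if $[(m-1)g,(m+2)g]$ meets both $\cF$ and $\cB$. The parent of a crowded cell is crowded. A cell is \emph{visited} if it has length $s$ or has a crowded parent. A visited cell is a \emph{leaf} if it is not crowded or has length $s_0$. The leaves tile $[0,N]$, and each has one of four types:
\begin{itemize}
\item type $\mathsf M$, if it is crowded;
\item type $\mathsf F$, if it is not crowded and meets $\cF$;
\item type $\mathsf B$, if it is not crowded and meets $\cB$;
\item type $\mathsf O$, if it is not crowded and meets neither set.
\end{itemize}
An $\mathsf F$ leaf is never adjacent to a $\mathsf B$ leaf, because the longer of the two would be crowded.

Let $S$ be the counting function of $\eta$. For every cell, define the rounded height
$$k_\Lambda:=\big\lfloor|\Lambda|^{-1/2}\big(S(z_\Lambda)-\rho z_\Lambda\big)\big\rfloor.$$
Given $k_\Lambda$, there are exactly $|\Lambda|^{1/2}$ possible integer values of $S(z_\Lambda)$. The \emph{code} $\cC$ consists of
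\begin{enumerate}
\item[(i)] the list of visited cells, together with the type of each leaf;
\item[(ii)] the numbers $k_\Lambda$ for all visited cells;
\item[(iii)] the values of $S$ on all $\mathsf M$ leaves.
\end{enumerate}

\begin{lemma}\label{l:code}
The expected number of leaves is at most $CN/s$, and $H(\cC)\le CN/s$.
\end{lemma}

We also use a weighted form of the rectangle bound from communication complexity \cite{KN97}.

\begin{lemma}\label{l:rect}
Let $X',Y',\cC$ take finitely many values. Suppose that for each value $\gamma$ of $\cC$ there are probability measures $\mu_\gamma,\mu'_\gamma$ and a number $a(\gamma)$ such that
$$\P(\cC=\gamma,\,X'=x,\,Y'=y)\le e^{a(\gamma)}\mu_\gamma(x)\mu'_\gamma(y)\qquad\text{for all }x,y.$$
Then $I(X';Y')\le2H(\cC)+\E a(\cC)$.
\end{lemma}

\begin{proof}
Mutual information is the smallest relative entropy of the joint law with respect to a product measure. Hence $I(X';Y'\mid\cC=\gamma)\le a(\gamma)-\log\P(\cC=\gamma)$. Average over $\gamma$ and use $I(X';Y')\le I(X';Y'\mid\cC)+H(\cC)$.
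\end{proof}

Lemma \ref{l:code} is proved in Section \ref{s:code}. Assuming it, we prove the proposition.

\begin{proof}[Proof of Proposition \ref{p:segment}]
A pointwise minimum of counting functions is a counting function. Let $\eta^{\mathsf F}$ be the configuration with the smallest counting function that equals $S$ on all $\mathsf F$ and $\mathsf M$ leaves. Let $\eta^{\mathsf B}$ be the configuration with the smallest counting function that equals $z-S(z)$ on all $\mathsf B$ and $\mathsf M$ leaves. Put
$$Y':=\Psi(W,G,\eta^{\mathsf F}),\qquad X':=\Psi(\widetilde W,\widetilde G,\eta^{\mathsf B}).$$
The $\mathsf F$ and $\mathsf M$ leaves cover $\cF$, and the $\mathsf B$ and $\mathsf M$ leaves cover $\cB$. Neither $\eta^{\mathsf F}$ nor $\eta^{\mathsf B}$ depends on $G$ or $\widetilde G$, so Lemma \ref{l:stable} applies conditionally on $(\eta,W,\widetilde W)$. Together with Lemmas \ref{l:hecke} and \ref{l:queue}, it gives a coupling with $\P((X,Y)\ne(X',Y'))\le Ct^{-100}$. By \eqref{e:perturb} and \eqref{e:fano},
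$$I(X;Y)\le I(X';Y')+C.$$

Fix a value $\gamma$ of the code, and let $n(\gamma)$ be the number of its $\mathsf O$ leaves. To each leaf $\Lambda$ of $\gamma$ that is not of type $\mathsf M$, we attach a function $\zeta_\Lambda$ of $\eta$ and a probability measure $\pi_\Lambda$.
\begin{itemize}
\item For type $\mathsf F$ or $\mathsf B$, let $\zeta_\Lambda$ be the sequence of steps of $S$ on $\Lambda$, and let $\pi_\Lambda$ be its Bernoulli product law.
\item For type $\mathsf O$, let $\zeta_\Lambda:=S(z_\Lambda)$, and let $\pi_\Lambda$ be uniform on the $|\Lambda|^{1/2}$ values allowed by $\gamma$.
\end{itemize}
Let $\zeta:=(\zeta_\Lambda)$ and $\pi:=\bigotimes\pi_\Lambda$. On the event $\{\cC=\gamma\}$, $\zeta$ lies in the support of $\pi$.

We estimate the unconditional law of $\zeta$ by revealing $\eta$ from left to right. The increment of $S$ across a cell $\Lambda$ takes any given value with probability at most $C_0|\Lambda|^{-1/2}$, for a constant $C_0\ge1$. Hence
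\begin{equation}\label{e:dom}
\P(\zeta=\omega)\le C_0^{\,n(\gamma)}\pi(\omega)\qquad\text{for every }\omega\text{ in the support of }\pi.
\end{equation}

Let $\zeta^{\mathsf F}$ consist of the coordinates of $\zeta$ indexed by the $\mathsf F$ leaves and by those $\mathsf O$ leaves whose right neighbour has type $\mathsf F$. Define $\zeta^{\mathsf B}$ in the same way. These two sets of coordinates are disjoint.

A maximal run of consecutive $\mathsf F$ leaves starts at $0$, or at the right end of an $\mathsf M$ leaf, or at the right end of an $\mathsf O$ leaf. In each case $\gamma$ and $\zeta^{\mathsf F}$ determine the value of $S$ at the start of the run, and hence along the whole run. So there is a deterministic map $\phi_\gamma$ into $\{0,1\}^N$ such that $\eta^{\mathsf F}=\phi_\gamma(\zeta^{\mathsf F})$ on $\{\cC=\gamma\}$. Similarly, $\eta^{\mathsf B}=\tilde\phi_\gamma(\zeta^{\mathsf B})$ on this event. Since $\zeta$, $(W,G)$ and $(\widetilde W,\widetilde G)$ are independent, \eqref{e:dom} gives
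\begin{multline*}
\P(\cC=\gamma,\,X'=x,\,Y'=y)\\
\le C_0^{\,n(\gamma)}\sum_\omega\pi(\omega)\,\P\big(\Psi(\widetilde W,\widetilde G,\tilde\phi_\gamma(\omega^{\mathsf B}))=x\big)\,\P\big(\Psi(W,G,\phi_\gamma(\omega^{\mathsf F}))=y\big).
\end{multline*}
Under $\pi$, the vectors $\omega^{\mathsf F}$ and $\omega^{\mathsf B}$ are independent. So the sum is a product probability measure in $(x,y)$. Lemmas \ref{l:rect} and \ref{l:code} now yield
$$I(X';Y')\le2H(\cC)+\E n(\cC)\log C_0\le CN/s.\qedhere$$
\end{proof}

\subsection{Proof of Lemma \ref{l:code}}\label{s:code}
Let $p_\Lambda$ be the probability that $\Lambda$ is visited. If $\Lambda\subset[21t,N-21t]$, then
\begin{equation}\label{e:visit}
p_\Lambda\le C(|\Lambda|/s)^{4/3}.
\end{equation}
This is trivial when $|\Lambda|=s$, and otherwise follows from Proposition \ref{p:apart} applied to the parent. For each length $g$ there are at most $Ct/g$ other cells. Since $t\le N/s$, we obtain
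\begin{equation}\label{e:sum}
\sum_\Lambda p_\Lambda\le\sum_\Lambda p_\Lambda^{5/6}\le Ct+C\sum_g\frac Ng\Big(\frac gs\Big)^{10/9}\le\frac{CN}s.
\end{equation}
This bounds the expected number of leaves.

If $\Lambda$ has a parent $\Lambda'$, put $d_\Lambda:=k_\Lambda-2k_{\Lambda'}$. If $|\Lambda|=s$, put $d_\Lambda:=k_\Lambda-k_{\Lambda''}$, where $\Lambda''$ is the preceding cell of length $s$; for the first such cell put $d_\Lambda:=k_\Lambda$. In each case, $|d_\Lambda|$ is at most $3$ plus $|\Lambda|^{-1/2}$ times the absolute value of a centred sum of at most $4|\Lambda|$ Bernoulli variables. So $\P(d_\Lambda=k)\le Ce^{-c|k|}$ for all $k\in\Z$.

Let $\xi_\Lambda$ be a null symbol if $\Lambda$ is not visited. Otherwise let it record $d_\Lambda$, whether $\Lambda$ is a leaf, and if so its type. The family $(\xi_\Lambda)$ determines parts (i) and (ii) of the code. A non-null value of $\xi_\Lambda$ with $d_\Lambda=k$ has probability at most $\min(p_\Lambda,Ce^{-c|k|})$. Using $-x\log x\le Cx^{11/12}$ and $-(1-x)\log(1-x)\le x$, we get
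$$H(\xi_\Lambda)\le p_\Lambda+C\sum_{k\in\Z}p_\Lambda^{5/6}e^{-c|k|/12}\le Cp_\Lambda^{5/6}.$$
By \eqref{e:sum}, parts (i) and (ii) have entropy at most $CN/s$.

Given (i) and (ii), there are at most $2^{s_0}\sqrt{s_0}$ possibilities for $S$ on each $\mathsf M$ leaf. By \eqref{e:visit}, the conditional entropy of part (iii) is at most
$$Cs_0\sum_{|\Lambda|=s_0}p_\Lambda\le Ct+CN(s_0/s)^{4/3}\le Ct+CNt^{-34/45}\le CN/s.$$
This proves the lemma.\qed

\subsection{Proof of Theorem \ref{t:info}}
By the Markov property and stationarity, $\cI(t,\ell)$ is nonincreasing in $t$. Also $\cI(t,\ell)\le\ell\log2$. So it suffices to consider large $t$.

For the upper bound, cut $\Z$ into blocks of $N$ sites. Construct $\eta_t$ from $\eta_0$, and $1-\eta_{-t}$ from $1-\eta_0$, using two independent families of clocks and coins. In each block, run the two closed systems with the same clocks and coins. This produces independent copies of the pair $(X,Y)$, one for each block. Let $\Gamma$ be a union of $m$ consecutive blocks. By \eqref{e:perturb}, the entropy bound following \eqref{e:speed}, and Proposition \ref{p:segment},
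\begin{equation}\label{e:blocks}
I(\eta_{-t}|_\Gamma;\eta_t|_\Gamma)\le m\big(I(X;Y)+Ct\big)\le CmN/s.
\end{equation}
Fix $\ell$ and $R$, and take $\Gamma$ to be the smallest such union containing $[-R,k\ell+R]$. By translation invariance and \eqref{e:super}, the left side of \eqref{e:blocks} is at least $k\,I(\eta_{-t}|_{[-R,R]};\eta_t|_{[1,\ell]})$. Divide by $k$, let $k\to\infty$, and then let $R\to\infty$. This gives $\cI(2t,\ell)\le C\ell/s$, as required.

For the lower bound, project $\E[\eta_t(0)\mid\eta_0]$ onto the orthogonal functions $\eta_0(x)-\rho$. Bessel's inequality gives
\begin{equation}\label{e:bessel}
\cV(t)\ge\rho(1-\rho)\sum_x\P(Z_t=x)^2.
\end{equation}
By Theorem \ref{t:second}, $Z_t$ lies with probability at least $1/2$ in a fixed set of at most $Ct^{2/3}$ sites. By the Cauchy--Schwarz inequality, the sum in \eqref{e:bessel} is at least $ct^{-2/3}$. Finally, \eqref{e:super} and Pinsker's inequality give
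\begin{equation}\label{e:pinsker}
\cI(t,\ell)\ge\ell\,\cI(t,1)\ge2\ell\,\cV(t)\ge c\,\ell\,t^{-2/3}.
\end{equation}
This completes the proof.\qed

\begin{remark}
Combining \eqref{e:bessel} and \eqref{e:pinsker} with the upper bound shows that $\sum_x\P(Z_t=x)^2$ is of order $t^{-2/3}$. In the $\ell^2$ sense, the second class particle is thus spread over the lattice as evenly as its fluctuation scale allows.
\end{remark}

\section{Relaxation of local functions}\label{s:var}

It remains to prove Theorem \ref{t:var}. We need the following lemma.

\begin{lemma}\label{l:fast}
If $f$ is local and $\tilde f(\rho)=\tilde f'(\rho)=0$, then $\int(P_tf)^2\,d\nu_\rho\le Ct^{-2/3-1/10}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:var}]
The function $\cV$ is nonincreasing, so the bounds on it follow from \eqref{e:pinsker} and Theorem \ref{t:info}. Write
$$f(\eta)=\tilde f(\rho)+\tilde f'(\rho)(\eta(0)-\rho)+f_0(\eta).$$
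Lemma \ref{l:fast} applies to $f_0$. Expand $\Var(P_tf)$ and bound the cross term by the Cauchy--Schwarz inequality.
\end{proof}

The lemma follows by inserting Theorem \ref{t:info} into the classical one-block argument; see \cite[Chapter 5]{KL99}.

\begin{proof}[Proof of Lemma \ref{l:fast}]
Consider ASEP on a ring of $N$ sites, started from $\nu:=\nu_\rho$. Let $\varphi_u$ be the density, with respect to $\nu$, of the law at time $u$ given the initial state. Thus $\varphi_u$ is random, and $\E$ will denote the average over the initial state. By \eqref{e:speed}, rotation invariance and the contractivity of $P_t$ on $L^2(\nu_\rho)$, it suffices to find one $u\in[t/2,t]$ with
\begin{equation}\label{e:goal}
\E\Big(\int f\varphi_u\,d\nu\Big)^2\le Ct^{-2/3-1/10}.
\end{equation}

The quantity $\E\int\varphi_u\log\varphi_u\,d\nu$ is the mutual information between the states of the ring at times $0$ and $u$. By \eqref{e:perturb}, \eqref{e:speed} and Theorem \ref{t:info},
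\begin{equation}\label{e:ring}
\E\int\varphi_u\log\varphi_u\,d\nu\le\cI(u,N)+Ct\le CNt^{-2/3}\qquad\text{for }u\in[t/2,t].
\end{equation}
Let $\sigma_i$ exchange the sites $i$ and $i+1$. The standard entropy production inequality \cite[Appendix 1, Section 9]{KL99} reads
$$\frac d{du}\int\varphi_u\log\varphi_u\,d\nu\le-\frac{1+q}2\sum_i\int\big(\sqrt{\varphi_u\circ\sigma_i}-\sqrt{\varphi_u}\big)^2d\nu.$$
Take expectations and integrate over $[t/2,t]$. By \eqref{e:ring} and rotation invariance, there is a $u\in[t/2,t]$ at which each term of the sum has expectation at most $Ct^{-5/3}$. Fix this $u$ and write $\varphi:=\varphi_u$. By the Cauchy--Schwarz inequality, $\E\|\varphi\circ\sigma_i-\varphi\|_{L^1(\nu)}^2\le Ct^{-5/3}$ for every $i$.

Let $L:=\lfloor t^{1/5}\rfloor$. After a translation, $f$ depends only on the sites $1,\dots,L$. Let $\bar f$ be the average of $f$ over all permutations of these sites. Each permutation is a product of at most $L^2$ of the $\sigma_i$, and each $\sigma_i$ preserves $\nu$. The triangle inequality therefore gives
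\begin{equation}\label{e:oneblock}
\E\Big(\int(f-\bar f)\varphi\,d\nu\Big)^2\le CL^4t^{-5/3}\le Ct^{-2/3-1/5}.
\end{equation}

Let $\hat\rho$ be the fraction of occupied sites among $1,\dots,L$. Comparing sampling with and without replacement shows that $\bar f=\tilde f(\hat\rho)+O(1/L)$. By the assumption on $f$, we then have $|\bar f|\le CL^{-3/4}$ on the set $E:=\{|\hat\rho-\rho|\le L^{-3/8}\}$. Hoeffding's inequality gives $\nu(E^c)\le2e^{-2L^{1/4}}$. Since $\int\bar f\,d\nu=0$,
$$\int\bar f\varphi\,d\nu=\int_E\bar f\,(\varphi-1)\,d\nu+\int_{E^c}\bar f\,(\varphi-1)\,d\nu.$$
The last term is bounded, and $\E\varphi=1$ by stationarity. So its second moment is at most $C\nu(E^c)$.

By \eqref{e:super} and \eqref{e:ring}, the mutual information between the initial state and the sites $1,\dots,L$ at time $u$ is at most $CLt^{-2/3}$. The function $\bar f\mathbf 1_E$ depends only on these sites, so Pinsker's inequality gives
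$$\E\Big(\int_E\bar f\,(\varphi-1)\,d\nu\Big)^2\le CL^{-3/2}\cdot Lt^{-2/3}\le Ct^{-2/3-1/10}.$$
Together with \eqref{e:oneblock}, this proves \eqref{e:goal}.
\end{proof}

\end{document}
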